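\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\uu}{\mathbf u}

\begin{document}

\title[The size of wandering domains]{Resonant phase locking and the size of wandering domains in near-integrable maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\small
\begin{quote}
\noindent{\bf Abstract.}
Exact symplectic perturbations of the twist map $(\theta,r)\mapsto(\theta+r,r)$ of $\T^n\times\R^n$, $n\geq2$, are studied in the Gevrey classes of order $\alpha\geq1$. It is proved that, for perturbations of size $\varepsilon$, the largest measure of a wandering set in a fixed bounded region is $\exp(-\varepsilon^{-a_\ast+o(1)})$, where $a_\ast=1/(2(n-1)\alpha)$. The same law holds for the Gromov capacity of wandering domains. This improves both the upper and the lower estimate of Lazzarini, Marco and Sauzin and closes the gap between their exponents. The large wandering domains surround a phase-locked motion with growing action. Near this motion the dynamics is reduced to a non-autonomous model system, and weak resonant terms are chosen so that an open set stays locked forever.
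\end{quote}
}

\section*{Introduction}

The actions of a near-integrable Hamiltonian system can drift over large distances~\cite{Ar64}, but for convex analytic or Gevrey systems the drift is exponentially slow~\cite{Nek77,Lo92,MS03}. Its speed was estimated from both sides in~\cite{MS03,BM11,Zh11,ZZ17}. A different question is how much phase volume can be carried away without return. For a map, this is the question of the size of its wandering sets.

Marco and Sauzin~\cite{MS04} constructed near-integrable Gevrey maps of $\T^n\times\R^n$ with wandering domains. Lazzarini, Marco and Sauzin~\cite{LMS19} posed the problem of estimating their size optimally in terms of the size $\varepsilon$ of the perturbation. In the Gevrey class of order $\alpha$, they obtained the following lower and upper bounds for the largest measure and capacity:
\begin{gather}\label{LMS}
\exp\big(-C\varepsilon^{-\frac1{2(n-1)(\alpha-1)}}\big)\quad(\alpha>1),\qquad
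\exp\big(-c\,\varepsilon^{-\frac1{2n\alpha}}\big)\quad(\alpha\geq1).
\end{gather}
We know of no later improvement of these bounds. The two exponents never agree, and the first one blows up as $\alpha\to1$, because the examples use bump functions to decouple the degrees of freedom exactly. We show that neither exponent is sharp, and that the true one is
\begin{gather*}
a_\ast=\frac{1}{2(n-1)\alpha}\qquad\text{for all } n\geq2,\ \alpha\geq1 .
\end{gather*}

The main part is the lower bound. Its plan resembles that of Sultanov's study of oscillators with decaying perturbations~\cite{Su23}. There a solution is written as a phase-locked motion plus a rescaled deviation, and averaging gives a pendulum-type model for the deviation. Weak time-dependent terms decide the stability in the model, and the conclusion is then transferred to the full system. In our setting the growing action plays the role of time. The Lyapunov functions of~\cite{Su23} are replaced by an iteration which cancels the remainder terms, so that no exact decoupling is needed.

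Several ideas are borrowed. The reference motion is an accelerator mode~\cite{Ch79} timed by Herman's synchronization mechanism~\cite{MS03}. Approximation of Hamiltonian maps by products of shears is known~\cite{Tu03,BT22,KPS25}. The iteration uses closed loops of controls, as in Coron's return method~\cite{Co07}, and its recursive form resembles the Solovay--Kitaev algorithm~\cite{DN06}. The upper bound combines Lochak's periodic averaging~\cite{Lo92} with the idea of crossing resonances from~\cite{BM11}. For individual orbits of flows, the exponent $a_\ast$ already occurs in the examples of~\cite{MS03,Zh11} and, for $\alpha=1$, in the stability estimates of~\cite{ZZ17}.

Section~\ref{sec1} formulates the problem, and Section~\ref{sec2} states the results. In Section~\ref{sec3} we construct the perturbation and derive the model system, which is studied in Section~\ref{sec4}. Section~\ref{sec5} treats the full system and completes the lower bound. The upper bound is proved in Section~\ref{sec6}. Examples and remarks end the paper.

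\section{Problem statement}\label{sec1}

Let $\T=\R/\Z$, $\A^n=\T^n\times\R^n$ with $n\geq2$, and
\begin{gather*}
\Phi_0(\theta,r)=(\theta+r,r).
\end{gather*}
Fix $\alpha\geq1$ and $L>0$. As in~\cite{LMS19}, we use the Gevrey norm
\begin{gather*}
\|v\|_{\alpha,L}=\sum_{\nu\in\Z_{\geq0}^{2n}}\frac{L^{\alpha(\nu_1+\dots+\nu_{2n})}}{\nu!^{\alpha}}\sup_{\A^n}|\partial^\nu v|,
\end{gather*}
summed over the components if $v$ is a vector. The case $\alpha=1$ is the analytic one. A map $\Phi$ is exact symplectic if the form $\Phi^\ast(r\,d\theta)-r\,d\theta$ is exact. Let $\mathcal S(\varepsilon)$ be the set of exact symplectic diffeomorphisms $\Phi=\Phi_0+v$ of $\A^n$ with $v:\A^n\to\R^{2n}$ and $\|v\|_{\alpha,L}\leq\varepsilon$.

A set $W$ is \emph{wandering} if $\Phi^t(W)\cap W=\varnothing$ for all $t\geq1$. Consider all wandering subsets of $\mathcal K=\T^n\times[-1,1]^n$ for all $\Phi\in\mathcal S(\varepsilon)$. Denote by $\mathfrak m(\varepsilon)$ the supremum of the measures of such Borel sets, by $\mathfrak c(\varepsilon)$ the supremum of the Gromov capacities of such domains, and by $\mathfrak r(\varepsilon)$ the supremum of the radii of such embedded Euclidean balls. Then
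\begin{gather}\label{sizes}
\pi\mathfrak r^2\leq\mathfrak c\leq(n!\,\mathfrak m)^{1/n}.
\end{gather}
Our aim is to find the rate at which these quantities decay as $\varepsilon\to0$.

As a motivating example, take a free rotor $(\theta_1,r_1)$ which receives a kick $q^{-1}\cos2\pi\theta_1$ once in $q$ steps. The points $(0,j/q)$, $j\in\Z$, form an orbit of the resulting $q$-step map. The phase is locked to the kicks, and the action grows, however large $q$ is. To make the map autonomous, the other angles must serve as a clock that triggers the kicks. Each kick then acts back on the clock, and the difficulty is to keep an open set of orbits locked in spite of this.

Below, $|\cdot|$ is the maximum norm and $D(R)=\{w=(x,y)\in\mathbb C^{n}\times\mathbb C^n:|w|<R\}$. We write $J\nabla h=(\partial_yh,-\partial_xh)$, and $\exp(h)$ is the time-one map of this field. A holomorphic map is called real if it is real for real arguments. The space of polynomials $h=\sum h_\nu w^\nu$ of degree at most $k$ with $h(0)=0$ is denoted by $\PP_k$, and
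\begin{gather*}
|h|_R=\sum|h_\nu|R^{\nu_1+\dots+\nu_{2n}},\qquad \|h\|=|h|_3.
\end{gather*}
A \emph{potential} is such a polynomial that depends only on $x$.

\section{Main results}\label{sec2}

The rescaled deviation from the locked motion will be described by the model system
\begin{gather}\label{model}
w_{m+1}=EK_{u_m}(w_m),\qquad E(x,y)=(x+y,y),\quad K_u(x,y)=(x,y+\nabla u(x)),
\end{gather}
in which the potentials $u_m$ are at our disposal. Let $d_\ast\geq3$ be an integer, $B\geq2$ and $\eta_\ast\in(0,1)$. A sequence $\uu=(u_m)_{m\in\Z}$ of potentials is \emph{admissible} if $\deg u_m\leq d_\ast$ and $\|u_m\|\leq B$. A \emph{$(d_\ast,B,\eta_\ast)$-system} is a recursion
\begin{gather}\label{full}
w_{m+1}=F\big(w_m;(u_{m+j})_{j\in\Z}\big),
\end{gather}
where $F(w;\uu)$ is defined for $w\in D(B+1)$ and admissible $\uu$, and
\begin{itemize}
\item[(F1)] $F$ is real, holomorphic in $w$ and any finite set of the $u_m$, and symplectic in $w$;
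\item[(F2)] $|F(w;\uu)-EK_{u_0}(w)|\leq\eta_\ast$;
\item[(F3)] $|F(w;\uu)-F(w;\uu')|\leq\eta_\ast^{P^2}$ if $P\geq1$ and $u_m=u_m'$ for $|m|<P$.
\end{itemize}
A real admissible sequence is \emph{confining} if every solution of \eqref{full} with $w_0\in D(1)$ satisfies $|w_m|\leq B$ for all $m\geq0$.

\begin{Th}\label{Th1}
For any $d_\ast$, $B$, $\eta_\ast$ there is $C>0$ such that for every large integer $N$ there exists a $(d_\ast,B,\eta_\ast)$-system with the following property. If it has a confining sequence, then some $\Phi\in\mathcal S(CN^{-2(n-1)})$ has a wandering ball in $\mathcal K$ of radius $\exp(-CN^{1/\alpha})$.
\end{Th}

The model system can imitate any small polynomial Hamiltonian flow.

\begin{Lem}\label{Lem1}
For all $k\geq2$ and $\eta>0$ there exist $\ell\geq1$ and potentials $u_0(h),\dots,u_{\ell-1}(h)$ of degree at most $k$, which are real affine functions of $h\in\PP_k$, such that the solutions of \eqref{model} satisfy $|w_\ell-\exp(h)(w_0)|\leq\eta$ whenever $w_0\in D(2)$ and $\|h\|\leq1/8$.
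\end{Lem}

In the full system an error of size $\eta_\ast$ is made at every step, and it has infinitely many Taylor coefficients. Nevertheless, potentials of a fixed degree can compensate for it for all time.

\begin{Th}\label{Th2}
There exist $d_\ast$, $B$, $\eta_\ast$, depending only on $n$, such that every $(d_\ast,B,\eta_\ast)$-system has a confining sequence.
\end{Th}

These two theorems give the lower bound.

\begin{Th}\label{Th3}
There is $C>0$ such that $\mathfrak r(\varepsilon)\geq\exp(-C\varepsilon^{-a_\ast})$ for all small $\varepsilon>0$.
\end{Th}

The exponent cannot be decreased.

\begin{Th}\label{Th4}
Let $0<a<a_\ast$ and let $\varepsilon$ be small enough. If $\Phi\in\mathcal S(\varepsilon)$, then every orbit starting in $\mathcal K$ satisfies $|r(t)-r(0)|\leq3$ for $0\leq t\leq\exp(\varepsilon^{-a})$. Consequently, $\mathfrak m(\varepsilon)\leq8^n\exp(-\varepsilon^{-a})$.
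\end{Th}

Theorems~\ref{Th3} and~\ref{Th4}, together with \eqref{sizes}, yield the main result.

\begin{Th}\label{Th5}
For all $n\geq2$, $\alpha\geq1$ and $L>0$,
\begin{gather*}
\lim_{\varepsilon\to0}\frac{\log|\log\mathfrak m(\varepsilon)|}{|\log\varepsilon|}
=\lim_{\varepsilon\to0}\frac{\log|\log\mathfrak c(\varepsilon)|}{|\log\varepsilon|}
=\lim_{\varepsilon\to0}\frac{\log|\log\mathfrak r(\varepsilon)|}{|\log\varepsilon|}
=\frac1{2(n-1)\alpha}.
\end{gather*}
\end{Th}

\section{Change of variables}\label{sec3}

This section proves Theorem~\ref{Th1}. Put $p=200d_\ast$ and $C_1=24\pi np^2L^\alpha+4n\alpha$, and fix an integer $M\geq2e^{1+C_1}$. Let $q$ be the least multiple of $N^{n-2}$ exceeding $\exp(C_1MN^{1/\alpha})$, and let
\begin{gather*}
\kappa=N^{1-n},\qquad\gamma=\frac{\pi}{\kappa q}.
\end{gather*}
The symbols $\OO$ and $o$ refer to $N\to\infty$. Since $q$ grows faster than any power of $N$, we have $1/q<\gamma<1$.

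\subsection{The phase-locked motion}
Let $\Theta$ be the time-one map of the equation
\begin{gather*}
\dot\psi=\frac\kappa\pi\left(\cos^2\pi\psi+\gamma^2\sin^2\pi\psi\right).
\end{gather*}
The solution with $\psi(0)=0$ satisfies $\tan\pi\psi(t)=\gamma^{-1}\tan(\pi t/q)$, so that $\Theta^q=\id+1$. Following Herman~\cite{He83}, define $U$ by $U'=\Theta+\Theta^{-1}-2\,\id$. It is periodic, because $\int_0^1U'=\int_0^1(\Theta-\id)(1-\Theta')=0$. Moreover, $U'=\OO(\kappa^2)$ on every fixed complex strip. Consider the exact symplectic map
\begin{gather*}
\Phi_\ast(\theta,r)=(\theta+r',r'),\qquad r'=r+U'(\theta_n)e_n.
\end{gather*}
In the symplectic variables $\psi=\theta_n$, $\varrho=r_n-\psi+\Theta^{-1}(\psi)$, its last factor is
\begin{gather}\label{clock}
\psi'=\Theta(\psi)+\varrho,\qquad\varrho'=\Theta^{-1}(\psi')-\psi.
\end{gather}

Let $\mathbf 1_t=1$ if $q$ divides $t$, and $\mathbf 1_t=0$ otherwise. The reference motion $\bar z_t=(\bar\theta(t),\bar r(t))$ is defined by
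\begin{gather*}
\bar z_{t+1}=\Phi_\ast\big(\bar z_t+\mathbf 1_t(0,e_1/q)\big),
\end{gather*}
with $\bar\theta(0)=0$, $\bar r_1(0)=0$, $\bar r_i(0)=N^{1-i}$ for $1<i<n$, and $\varrho=0$. Thus $\bar\theta_i(t)=tN^{1-i}$ for $1<i<n$, and $\bar\theta_n(t)=\psi(t)$. At the times $t=jq$ we have $\bar\theta=0$ in $\T^n$ and $\bar r_1=j/q$.

Put $\beta_t=\dot\psi(t)/\dot\psi(0)\in[\gamma^2,1]$. Along this motion the Jacobian matrices of \eqref{clock} are
\begin{gather*}
\begin{pmatrix}\beta_{t+1}/\beta_t&1\\0&\beta_t/\beta_{t+1}\end{pmatrix}.
\end{gather*}
A product of at most $q$ consecutive ones is $\OO(q^5)$. The product over $0\leq t<q$ is the shear with coefficient $S=\sum_{t=0}^{q-1}(\beta_t\beta_{t+1})^{-1}\in[q,q^5]$. The second derivatives of $\Phi_\ast$ are bounded, so variation of constants gives the following fact.
\begin{itemize}
\item[(V)] A complex orbit of $\Phi_\ast$ that starts within $\OO(q^{-12})$ of $\bar z_{jq}+(0,e_1/q)$ stays within $\OO(q^{-7})$ of the reference motion for the next $q$ steps. Errors of size $\zeta\leq q^{-14}$ added at each step change it by $\OO(q^6\zeta)$.
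\end{itemize}
By Cauchy's estimates, the $q$th iterate of \eqref{clock} has second derivatives $\OO(q^{17})$ for $|\psi|,|\varrho|\leq q^{-12}$. It fixes the curve $\varrho=0$ pointwise and preserves area, so $\partial\varrho'/\partial\varrho=1$ on this curve. Therefore it has the form
\begin{gather}\label{twist}
\psi'=\psi+S\varrho+\OO\big(q^{17}|\varrho|(|\psi|+|\varrho|)\big)\pmod 1,\qquad \varrho'=\varrho+\OO(q^{17}|\varrho|^2).
\end{gather}

\subsection{The trigger}
The times $t=jq$ can be detected by a trigonometric polynomial of low degree.

\begin{Lem}\label{Lem2}
There is a real trigonometric polynomial $G(\theta)$, of degree at most $MN$ in each variable, such that $|G|\leq1$ on $\T^n$ and $|G(\bar\theta(t))-\mathbf 1_t|\leq1/q$ for all $t$.
\end{Lem}

\begin{proof}
Let $q'=q/N^{n-2}$, so that $\gamma=\pi N/q'$. For $1\leq j<q'/2$ put $\xi_j=\gamma^{-1}\tan(\pi j/q')\geq j/N$. The function
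\begin{gather*}
G_0(\psi)=\prod_{j=1}^{MN}\frac{1-\xi^2/\xi_j^2}{1+\xi^2},\qquad\xi=\tan\pi\psi,
\end{gather*}
is a trigonometric polynomial of degree $MN$ with $G_0(0)=1$. If $|\xi|\geq M/2$, the modulus of the $j$th factor is at most $\max\{\xi^{-2},\xi_j^{-2}\}\leq4N^2/j^2$. Hence
\begin{gather}\label{G0}
|G_0|\leq(2e/M)^{2MN}\leq1/q\qquad\text{for }|\xi|\geq M/2.
\end{gather}
For $|\xi|\leq M/2$ write $\gamma\xi=\tan\varphi$ and use the identity
\begin{gather*}
\prod_{1\leq j<q'/2}\Big(1-\frac{\xi^2}{\xi_j^2}\Big)=\frac{\sin q'\varphi}{q'\tan\varphi}\,(1+\gamma^2\xi^2)^{q'/2}.
\end{gather*}
For large $N$ the right-hand side has modulus at most $\exp(N\xi^2/M)$. The product of the factors with $j>MN$ is at least $\exp(-2\xi^2\sum_{j>MN}N^2/j^2)\geq\exp(-2N\xi^2/M)$. Thus $|G_0|\leq\big(e^{3\xi^2/M^2}/(1+\xi^2)\big)^{MN}$. This is at most $1$, since $\log(1+s)\geq3s/M^2$ on $[0,M^2/4]$ by concavity.

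Now set
\begin{gather*}
G(\theta)=G_0(\theta_n)\prod_{1<i<n}\Big(\frac{\sin\pi N\theta_i}{N\sin\pi\theta_i}\Big)^2.
\end{gather*}
If $N^{n-2}$ does not divide $t$, the factor with the least $i$ such that $N^{i-1}\nmid t$ vanishes at $\bar\theta(t)$. Otherwise $t\equiv jN^{n-2}\pmod q$ with $|j|\leq q'/2$. Then $G(\bar\theta(t))$ equals $1$ for $j=0$, vanishes for $0<|j|\leq MN$, and is estimated by \eqref{G0} for $|j|>MN$.
\end{proof}

Put $g=1-(1-G^p)^p$. We have $|G(\theta)|\leq\exp(2\pi nMN|\im\theta|)$, and hence $\nabla G=\OO(N)$ for $|\im\theta|\leq1/N$. It follows that, for complex $\theta$,
\begin{gather}\label{gest}
g(\theta)=\mathbf 1_t+\OO(q^{-p/3})\qquad\text{if }|\theta-\bar\theta(t)|\leq q^{-1/2}.
\end{gather}

\subsection{The perturbation}
Fix a real trigonometric polynomial $f$ with $f(\varphi)=\varphi+\OO(\varphi^p)$ as $\varphi\to0$. Let $S_i=q$ for $i<n$, $S_n=S$, and
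\begin{gather*}
\sigma=q^{-20},\qquad\sigma_i=\sigma\sqrt{S_i},\qquad Z=\sigma^{-d_\ast},\qquad T=Z/q\in\Z.
\end{gather*}
For an admissible $\uu$, define $\Phi=\Phi_\ast\circ\exp(H)$, where
\begin{gather}\label{Hdef}
H=-\frac{g(\theta)}{q}\left\{f(\theta_1)+\frac{\sigma^2}{Z}\sum_{m\in\Z}e^{-\pi(r_1-mT-q)^2}\,u_m\Big(\frac{f(\theta_1)}{\sigma_1},\dots,\frac{f(\theta_n)}{\sigma_n}\Big)\right\}.
\end{gather}
By the choice of $Z$, the expression in braces is $\OO(1)$ on every fixed strip. For real $\uu$, the map $\Phi$ is an exact symplectic diffeomorphism of $\A^n$. Let us estimate its distance from $\Phi_0$.

Cauchy's estimates give, for a scalar function $v$,
\begin{gather}\label{gev}
\|v\|_{\alpha,L}\leq\Big(\sum_{k\geq0}(L^\alpha/s)^k\,k!^{1-\alpha}\Big)^{2n}\sup_{|\im z|<s}|v(z)|.
\end{gather}
Taking $s=2L^\alpha$, we get $\|\Phi_\ast-\Phi_0\|_{\alpha,L}=\OO(\kappa^2)$. Next take $s=2L^\alpha N^{1/\alpha-1}$. The sum in \eqref{gev} is then
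\begin{gather*}
\sum_k2^{-k}\big(N^{k/\alpha}/k!\big)^{\alpha-1}\leq2\exp\big((\alpha-1)N^{1/\alpha}\big).
\end{gather*}
On the strip $|\im z|<3s$ we have $H=\OO\big(q^{-1}\exp(12\pi np^2L^\alpha MN^{1/\alpha})\big)$. On the strip $|\im z|<s$, the difference $\Phi-\Phi_\ast$ satisfies the same estimate with an extra factor $1/s$. By the choice of $C_1$, we obtain $\|\Phi-\Phi_\ast\|_{\alpha,L}=\OO(Nq^{-1/2})$. Thus $\Phi\in\mathcal S(CN^{-2(n-1)})$.

\subsection{Rescaling and averaging}
Near $\bar z_{jq}$ introduce the variables $w=(x,y)$ by
\begin{gather}\label{scale}
\theta_i=\sigma_ix_i,\qquad\varrho_i=\frac{\sigma^2}{\sigma_iZ}\,y_i,
\end{gather}
where $\varrho_i=r_i-\bar r_i(jq)$ for $i<n$ and $\varrho_n=\varrho$. This change multiplies the symplectic form by a constant. Let $F(w;\uu)$ be the map $\Phi^{qZ}$, written in these variables near $\bar z_0$ and $\bar z_{qZ}=\bar z_0+(0,Te_1)$. The translation $r_1\mapsto r_1+T$ commutes with $\Phi_\ast$ and shifts the index $m$ in \eqref{Hdef}. So the successive passages are governed by \eqref{full}.

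We estimate $F$ for $w\in D(B+1)$ under the weaker assumption
\begin{gather}\label{wide}
\|u_0\|\leq B,\qquad\|u_m\|\leq B+q^{m^2}\quad(m\neq0).
\end{gather}
If $r_1$ is within distance $1$ of $[0,T]$, the $m$th Gaussian in \eqref{Hdef} has modulus at most $e^{-q^2m^2}$ for $m\neq0$. These terms therefore contribute $\OO(e^{-q})$. Let $0\leq t<qZ$. By \eqref{gest}, on the complex $q^{-1/2}$-neighbourhood of $\bar z_t$,
\begin{gather*}
H=\mathbf 1_tH_0+\OO(q^{-p/3}),\qquad H_0=-\frac{\theta_1}q-\frac{\sigma^2}{qZ}\,e^{-\pi(r_1-q)^2}u_0(x).
\end{gather*}
Hence $\exp(H)=\exp(\mathbf 1_tH_0)+\OO(q^{-p/4})$ on the neighbourhood of half this radius.

Consider the $q$ steps that begin at time $jq$, and assume that $w=\OO(1)$ at this time. By (V), the errors $\OO(q^{-p/4})$ change the final value of $w$ by $\OO(q^{9-p/4}Z/\sigma)$, which is $\OO(1/(qZ))$ because $p=200d_\ast$. Along the flow of $H_0$, after subtracting the uniform drift $1/q$ of $r_1$, we have
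\begin{gather*}
\dot x=\OO(\sigma/Z),\qquad\dot y=q^{-1}e^{-\pi(r_1-q)^2}\nabla u_0(x).
\end{gather*}
Finally, by \eqref{twist} and \eqref{scale}, the map $\Phi_\ast^q$ acts as $(x,y)\mapsto(x+y/Z,y)+\OO(q^{17}\sigma/Z)$. Altogether, these $q$ steps give
\begin{gather}\label{block}
y'=y+\omega_j\nabla u_0(x)+\OO\Big(\frac1{qZ}\Big),\qquad x'=x+\frac{y'}Z+\OO\Big(\frac1{qZ}\Big),
\end{gather}
where $\omega_j=\int_{j/q}^{(j+1)/q}e^{-\pi(s-q)^2}ds$.

The positive numbers $\omega_j$ have sum $1-o(1)$ over $0\leq j<2q^2$, and sum $o(1)$ over the remaining $j$. During the first $2q^2$ applications of \eqref{block}, $x$ changes by $o(1)$ and $y$ changes by $\nabla u_0(x)+o(1)$. During the remaining $Z-2q^2$, $y$ changes by $o(1)$ and $x$ changes by $y+o(1)$. Induction on $j$ shows at the same time that $w$ stays bounded, so \eqref{block} applies throughout. Hence
\begin{gather*}
F(w;\uu)=EK_{u_0}(w)+o(1)
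\end{gather*}
uniformly under \eqref{wide}. This gives (F1) and (F2) for large $N$.

If $\uu,\uu'$ are as in (F3), then $\uu+\lambda(\uu'-\uu)$ satisfies \eqref{wide} for complex $|\lambda|\leq q^{P^2}/(2B)$. The Schwarz lemma in $\lambda$ gives $|F(w;\uu')-F(w;\uu)|\leq4Bq^{-P^2}\leq\eta_\ast^{P^2}$, which is (F3).

Now let $\uu$ be confining, and let $W\subset\mathcal K$ be the real neighbourhood of $\bar z_0$ given by $|w|<1$. On $W$ we have $|r_1|\leq\sigma$. The estimates above apply to every passage, so all orbits from $W$ satisfy $r_1(t)\geq1/(2q)$ for $t\geq1$. Thus $W$ is wandering. By \eqref{scale}, it contains a ball of radius $q^{-C}$, and $\log q=\OO(N^{1/\alpha})$. Theorem~\ref{Th1} is proved.

\section{Analysis of the model system}\label{sec4}

\begin{proof}[Proof of Lemma~\ref{Lem1}]
For $u=-\sum x_i^2$ we have $(EK_u)^4=\id$. Hence $K_v=(EK_u)^3EK_{u+v}$ and $E^{-1}=K_u(EK_u)^3$ are compositions of steps of \eqref{model}. For $v=-\frac12\sum x_i^2$, the map $K_vEK_v$ is $(x,y)\mapsto(y,-x)$. Together with the maps $K_v$ for quadratic $v$, it generates $\mathrm{Sp}(2n,\R)$. So every real linear symplectic map is such a composition.

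Powers of real linear forms span $\PP_k$. Write $h=\sum_ic_i(h)\lambda_i^{k_i}$ with fixed real linear forms $\lambda_i\neq0$ and real linear functionals $c_i$. Choose $A_i\in\mathrm{Sp}(2n,\R)$ with $\lambda_i=x_1\circ A_i$. Then $\exp(c\lambda_i^{k_i})=A_i^{-1}K_{-cx_1^{k_i}}A_i$. If $\|h\|\leq1/8$, the trajectories of $h$ from $D(2)$ stay in $D(9/4)$ for unit time. By the Lie--Trotter formula, $\big(\prod_i\exp(c_i(h)\lambda_i^{k_i}/j)\big)^j\to\exp(h)$ as $j\to\infty$, uniformly in these $h$ and on $D(2)$. It remains to fix a large $j$.
\end{proof}

The next lemma shows that Hamiltonians of degree $\OO(d)$, applied in slightly sheared coordinates, produce all Hamiltonians of degree $d^2$ at the cost $d^{\OO(d)}$. From here to the end of Section~\ref{sec5}, $\Lambda$ denotes various quantities of the form $d^{Cd}$, where $C$ depends \emph{only on $n$}.

Let $d$ be a large integer, $R\in[1,2]$ and $\tau=d^{-2}$. For $b=(s,t)\in[-\tau,\tau]^{2n}$ put $\Gamma_b=Y_t\circ X_s$, where
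\begin{gather*}
X_s:\ y_i\mapsto y_i+s_i(x_i/R)^d,\qquad Y_t:\ x_i\mapsto x_i+t_i(y_i/R)^d,\qquad i=1,\dots,n,
\end{gather*}
and the other coordinates are unchanged. These maps are symplectic, and $|\Gamma_b^{\pm1}-\id|\leq\tau$ on $D(R-\tau)$.

\begin{Lem}\label{Lem3}
There exist a set $\mathcal B\subset[-\tau,\tau]^{2n}$ of $(4d^2+1)^{2n}$ points and real linear maps $k\mapsto k_b$ from $\PP_{d^2}$ to $\PP_{4nd}$, $b\in\mathcal B$, such that
\begin{gather*}
k=\sum_{b\in\mathcal B}k_b\circ\Gamma_b,\qquad\|k_b\|\leq\Lambda|k|_R.
\end{gather*}
\end{Lem}

\begin{proof}
It suffices to consider a monomial
\begin{gather*}
k=\prod_i(x_i/R)^{dl_i+\mu_i}(y_i/R)^{dm_i+\nu_i},\qquad0\leq\mu_i,\nu_i<d,\quad0\leq l_i,m_i\leq d.
\end{gather*}
Put $v=\prod_ix_i^{m_i+\mu_i}y_i^{l_i+\nu_i}\in\PP_{4nd}$. By the binomial formula, the coefficient of $\prod_is_i^{l_i}t_i^{m_i}$ in $v\circ\Gamma_b$ equals
\begin{gather*}
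k\cdot\prod_i\binom{m_i+\mu_i}{m_i}\binom{dm_i+\nu_i+l_i}{l_i}R^{\mu_i+\nu_i},
\end{gather*}
and the numerical factor is at least $1$.

In each coordinate of $b$, the polynomial $v\circ\Gamma_b$ has degree at most $4d^2$. Choose $4d^2+1$ nodes in $[-\tau,\tau]$ that maximize the modulus of the Vandermonde determinant. Their Lagrange basis polynomials are bounded by $1$ on this interval. By Markov's inequality, applied at most $d$ times, their coefficients of order at most $d$ are bounded by $(16d^4/\tau)^d\leq\Lambda$. Let $\mathcal B$ be the product grid. Interpolation expresses the above coefficient as a combination of the polynomials $v\circ\Gamma_b$, $b\in\mathcal B$, with real weights bounded by $\Lambda$. Since $\|v\|\leq3^{4nd}$, the lemma follows.
\end{proof}

\section{Analysis of the full system}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{Th2}]
A \emph{word} is a finite piece of an admissible sequence. Put $\eta(d)=\exp(-d^{6/5})$. We say that system \eqref{full} has property $\mathbf H(d,R)$ if there is a real holomorphic family of words $\mathcal W(h)$ of a common length $\ell$, defined for $h\in\PP_{4nd}$ with $\|h\|<e^{-d}$, such that the following holds. Let $\uu$ be any two-sided concatenation of words of the family, with $\mathcal W(h)$ in the positions $0,\dots,\ell-1$. Then for all $w_0\in D(R)$,
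\begin{gather*}
|w_m|\leq B\quad(0\leq m\leq\ell),\qquad|w_\ell-\exp(h)(w_0)|\leq\eta(d).
\end{gather*}

By (F2) and Cauchy's estimates, $F$ has a Lipschitz constant $C_B\geq1$ on $|w|\leq B$ that depends only on $n$, $d_\ast$ and $B$. Assume that
\begin{gather}\label{etas}
\eta_\ast\leq e^{-1}(2C_B)^{-3}.
\end{gather}
In Steps 1--3 we show that, for $R\in[1,2]$ and all $d$ above a threshold depending only on $n$,
\begin{gather}\label{step}
\mathbf H(d,R)\ \Longrightarrow\ \mathbf H(d',R'),\qquad d'=\lfloor d^{3/2}\rfloor,\quad R'=(1-d^{-1/5})(R-5\tau).
\end{gather}
Write $\eta=\eta(d)$. Note that $\Lambda\eta^{1/2}\to0$ as $d\to\infty$ for every choice of the constant in $\Lambda$.

\emph{Step 1: a loop of shears.} Let $k\in\PP_{d^2}$ and $|k|_R<\eta^{1/2}$. For each $b=(s,t)\in\mathcal B$ in turn, list the following Hamiltonians:
\begin{itemize}
\item that of $X_{s/9^d}$, repeated $9^d$ times, and then that of $Y_{t/9^d}$, repeated $9^d$ times;
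\item the polynomial $k_b$ of Lemma~\ref{Lem3}, once;
\item that of $Y_{-t/9^d}$, repeated $9^d$ times, and then that of $X_{-s/9^d}$, repeated $9^d$ times.
\end{itemize}
The list has length $P$, where $9^d\leq P\leq\Lambda$. Add $P$ zeros at each end, and call the result $h_1,\dots,h_{3P}$. All these polynomials lie in $\PP_{4nd}$ and satisfy $\|h_j\|<e^{-d}$. So we can form the word
\begin{gather*}
\mathcal V(k)=\mathcal W(h_1)\cdots\mathcal W(h_{3P}).
\end{gather*}

Place $\mathcal V(k)$, starting at position $0$, in any concatenation of words $\mathcal W(\cdot)$, and let $w_0\in D(R-5\tau)$. Let $\Gamma^j$ be the composition $\exp(h_j)\circ\dots\circ\exp(h_1)$ for $k=0$. Each $\Gamma^j$ equals $\Gamma_{b'}$ for some $b'\in[-\tau,\tau]^{2n}$, and $\Gamma^0=\Gamma^{3P}=\id$. At the position $j$ of $k_b$ we have $\Gamma^{j-1}=\Gamma^j=\Gamma_b$. The first two derivatives of $(\Gamma^j)^{\pm1}$ are bounded by $\Lambda$ on $D(R-2\tau)$.

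Put $v_j=(\Gamma^j)^{-1}(w_{j\ell})$. As long as $v_{j-1}\in D(R-4\tau)$, property $\mathbf H(d,R)$ gives
\begin{gather*}
v_j-v_{j-1}=\begin{cases}J\nabla(k_b\circ\Gamma_b)(v_{j-1})+\OO(\Lambda\eta)&\text{at the position of }k_b,\\ \OO(\Lambda\eta)&\text{elsewhere.}\end{cases}
\end{gather*}
By induction, $|v_j-v_0|\leq\Lambda\eta^{1/2}<\tau$ for all $j$. In particular, $|w_m|\leq B$ throughout the word. Replacing $v_{j-1}$ by $v_0$ on the right costs $\OO(\Lambda\eta)$. Summing over $j$ and using Lemma~\ref{Lem3}, we obtain
\begin{gather}\label{resp}
w_{3P\ell}=w_0+J\nabla k(w_0)+\OO(\Lambda\eta).
\end{gather}
Let $\mathcal M_k$ be the map $w_0\mapsto w_{3P\ell}$ in the case when all the words outside $\mathcal V(k)$ are $\mathcal W(0)$. By (F1), it is symplectic, real, and holomorphic in $(w_0,k)$.

\emph{Step 2: exact matching of a jet.} Let $h\in\PP_{4nd'}$ and $\|h\|<e^{-d'}$. Since $e^{-d'}<\eta$, \eqref{resp} gives
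\begin{gather*}
\xi_{k,h}:=\exp(-h)\circ\mathcal M_k-\id=J\nabla k+\OO(\Lambda\eta)\qquad\text{on }D(R-5\tau).
\end{gather*}
For a holomorphic vector field $\xi$ on this polydisc, let $\mathcal T\xi\in\PP_{d^2}$ be the Taylor polynomial of degree $d^2$ of the function $\int_0^1J^{-1}\xi(sw)\cdot w\,ds$. Then $\mathcal T(J\nabla k)=k$. Since $(R/(R-5\tau))^{d^2}$ is bounded, Cauchy's estimates give $|\mathcal T\xi|_R\leq\Lambda\sup|\xi|$.

Hence the holomorphic map $k\mapsto k-\mathcal T\xi_{k,h}$ sends the ball $|k|_R<\eta^{1/2}$ into the ball of radius $\Lambda\eta$. By Cauchy's estimates, it is a contraction of the ball $|k|_R\leq\eta^{1/2}/2$. Its fixed point $k(h)$ is real and holomorphic in $h$, and $\xi=\xi_{k(h),h}$ satisfies $\mathcal T\xi=0$.

We claim that $\xi(w)=\OO(|w|^{d^2})$. The linear term of $\mathcal T\xi$ gives $\xi(0)=0$. For $A=D\xi(0)$, the quadratic term gives $A^{\top}J=JA$. Since $I+A$ is symplectic, this implies $(2I+A^\top)JA=0$, and so $A=0$, because $A$ is small. Suppose that the first nonzero homogeneous term of $\xi$ has degree $j$ with $2\leq j<d^2$. As $\id+\xi$ is symplectic, this term is a Hamiltonian field. Its Hamiltonian is the term of degree $j+1$ of $\mathcal T\xi$, which is zero. This contradiction proves the claim.

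By the Schwarz lemma, $|\xi|\leq\Lambda\eta^{1/2}(1-d^{-1/5})^{d^2}\leq\frac14\exp(-d^{9/5})$ on $D(R')$. Therefore
\begin{gather}\label{match}
|\mathcal M_{k(h)}-\exp(h)|\leq\tfrac12\eta(d')\qquad\text{on }D(R').
\end{gather}

\emph{Step 3: the influence of neighbouring words.} Put $\mathcal W'(h)=\mathcal V(k(h))$. Each of these words begins and ends with $P$ copies of $\mathcal W(0)$. Consider any concatenation of them with $\mathcal W'(h)$ at position $0$. Within distance $P\ell$ of this word, it coincides with the sequence used to define $\mathcal M_{k(h)}$. By Step 1, the solutions for both sequences stay in $|w|\leq B$. By (F3) and \eqref{etas}, their final values differ by at most
\begin{gather*}
(2C_B)^{3P\ell}\eta_\ast^{(P\ell)^2}\leq e^{-P\ell}\leq\exp(-9^d)\leq\tfrac12\eta(d').
\end{gather*}
Together with \eqref{match}, this proves \eqref{step}.

\emph{Step 4: the constants and the limit.} Start from $R_0=2$ and a large $d_0=d_0(n)$, and define $(d_j,R_j)$ by \eqref{step}. If $d_0$ is large enough, then $\sum_j(2d_j^{-1/5}+5d_j^{-2})<1$, so that $R_j>1$ for all $j$. Put $d_\ast=4nd_0$, and apply Lemma~\ref{Lem1} with degree $d_\ast$ and accuracy $\eta(d_0)/2$. Choose $B$ so that $B-1$ bounds the norms of all the potentials and all the intermediate points occurring there. Then choose $\eta_\ast$ so small that \eqref{etas} holds and (F2) implies $\mathbf H(d_0,2)$. All these choices depend only on $n$.

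By \eqref{step}, property $\mathbf H(d_j,R_j)$ holds for every $j$, with words $\mathcal W_j(h)$ of lengths $\ell_j\to\infty$. Let $\uu^j$ be the periodic repetition of $\mathcal W_j(0)$. The sequences $\uu^{j+1}$ and $\uu^j$ agree for $|m|<\ell_j$, so they converge termwise to a real admissible sequence $\uu$. For $\uu^j$, the solutions from $D(1)$ satisfy $|w_m|\leq B$ for $0\leq m\leq\ell_j$. By (F3), we may pass to the limit for each fixed $m$. Hence $\uu$ is confining.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th3}]
Take $d_\ast$, $B$, $\eta_\ast$ from Theorem~\ref{Th2}. Apply Theorem~\ref{Th1} with the least $N$ such that $CN^{-2(n-1)}\leq\varepsilon$. Then $N^{1/\alpha}=\OO(\varepsilon^{-a_\ast})$.
\end{proof}

\section{The upper bound}\label{sec6}

The auxiliary notation of Sections~\ref{sec3}--\ref{sec5} is not used here. We write $\|x\|_\Z$ for the distance from $x$ to the integer lattice. A \emph{$\zeta$-orbit} of a map $\Psi$ is a real sequence such that $|z_{t+1}-\Psi(z_t)|\leq\zeta$ as long as $z_t$ is in the domain of $\Psi$.

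Let $\id+v$, $v=(v_1,v_2)$, be exact symplectic, so that $(\id+v)^\ast(r\,d\theta)-r\,d\theta=dS$. The function $b=r\cdot v_1-S$ is periodic in $\theta$, and $db=v_1\,dr-v_2\,d\theta-v_2\,dv_1$. Thus
\begin{gather}\label{ham}
v=J\nabla b+\OO(|v||Dv|).
\end{gather}

The following lemma is a version for maps of Lochak's estimate~\cite{Lo92}. Its proof uses the interpolation of a near-identity map by a flow~\cite{Ne84,BG94}, estimated by finite differences as in~\cite{GV24}.

\begin{Lem}\label{Lem4}
There exist $c_0,c>0$, depending only on $n$, with the following property. Let $T\geq1$ be an integer, $T\omega\in\Z^n$, $r_\ast\in\R^n$, $0<s\leq1$, and $0<\mu:=T\rho/s\leq c_0$. Let $\Psi(\theta,r)=(\theta',r')$ be real, holomorphic and exact symplectic for $|\im\theta|<s$, $|r-r_\ast|<\rho$, and let
\begin{gather*}
|\theta'-\theta-\omega-(r-r_\ast)|\leq c_0\rho,\qquad|r'-r|\leq c_0\rho^2.
\end{gather*}
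Then every $\zeta$-orbit with $|r(0)-r_\ast|\leq c_0\rho$ satisfies $|r(t)-r_\ast|\leq\rho/4$ for $0\leq t\leq c\rho^3s/(\zeta+e^{-c/\mu})$.
\end{Lem}

\begin{proof}
We first work in the coordinates $(\theta/s,(r-r_\ast)/(\rho s))$. Let $\mathcal D$ be the real set $|r-r_\ast|\leq\rho/2$, and let $\mathcal D_\beta$ be its complex $\beta$-neighbourhood in these coordinates. On $\mathcal D_{1/4}$, the iterates $\Psi^j$, $j\leq T$, differ from translations by $\OO(\mu)$. So they have Lipschitz constant at most $2$ near $\mathcal D$, and a lift $f$ of $\Psi^T$ satisfies $f=\id+\OO(\mu)$.

The generating function of $f$ differs from that of the identity by a function $A$, periodic in the angles, with $\nabla A=\OO(\mu)$. Replacing $A$ by $\lambda A$, we get exact symplectic maps $f_\lambda=\id+\OO(|\lambda|\mu)$ on $\mathcal D_{1/5}$ for complex $|\lambda|\leq c/\mu$. Let $U_\lambda$ be the operator of composition with $f_\lambda$. The formal vector field
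\begin{gather*}
\sum_{j\geq1}\lambda^jV_j=\sum_{k\geq1}\frac{(-1)^{k-1}}{k}(U_\lambda-1)^k\,\id
\end{gather*}
has the formal time-one map $f_\lambda$, and only the terms with $k\leq j$ contribute to $V_j$. For $|\lambda|\leq c/(j\mu)$, the first $j$ iterates of $f_\lambda$ are defined on $\mathcal D_{1/6}$ and move points by less than $1$. Then $|(U_\lambda-1)^k\,\id|\leq2^k$ for $k\leq j$, and Cauchy's estimate gives $|V_j|\leq(Cj\mu)^j$ on $\mathcal D_{1/6}$.

Each $V_j$ has a periodic Hamiltonian, by induction on $j$. Indeed, composing $f_\lambda$ with the inverse time-one map of $\sum_{i<j}\lambda^iV_i$ gives an exact symplectic map $\id+\lambda^jV_j+\OO(\lambda^{j+1})$, and \eqref{ham} applies. Take $m=\lfloor c'/\mu\rfloor$ with a small $c'$. For $|\lambda|\leq e$, the field $\sum_{j\leq m}\lambda^jV_j$ is $\OO(\mu)$, and its time-one map agrees with $f_\lambda$ to order $m$ in $\lambda$. By the Schwarz lemma, at $\lambda=1$ the two maps differ by $\OO(e^{-m})$ on $\mathcal D_{1/7}$. In particular, $\sum_{j\leq m}V_j=f-\id+\OO(\mu^2)$.

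Let $\mathcal E$ be the Hamiltonian of this field in the original coordinates. On $\mathcal D$ we have $\partial_r\mathcal E=T(r-r_\ast)+\OO(c_0T\rho)$ and $\partial_\theta\mathcal E=\OO(c_0T\rho^2)$. So, up to a constant,
\begin{gather*}
\mathcal E=\frac T2\sum_i(r_i-r_{\ast i})^2+\OO(c_0T\rho^2).
\end{gather*}
Over $T$ steps of a $\zeta$-orbit in $\mathcal D$, the value of $\mathcal E$ changes by $\OO(T\zeta/(\rho s)+e^{-c/\mu})$, and $r$ changes by at most $c_0\rho+T\zeta$. If $c_0$ is small, the orbit can reach $|r-r_\ast|=\rho/5$ only after $\mathcal E$ has grown by $T\rho^2/100$. This gives the stated time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th4}]
Put $\delta=(a_\ast-a)/6$ and $Q=\varepsilon^{-1/(2(n-1))}$, so that $Q^{1/\alpha}=\varepsilon^{-a_\ast}$.

\emph{Step 1: analytic approximation.} Let $s=cQ^{1/\alpha-1}$ and $\zeta=\exp(-cQ^{1/\alpha})$ with a small $c>0$. There is a real exact symplectic map $\Psi$, holomorphic for $|\im z|<s$, such that $\Psi-\Phi_0$ and each of its derivatives are $\OO(\varepsilon)$ there, and $|\Phi-\Psi|\leq\zeta$ on the real set $|r|\leq5$.

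For $\alpha=1$ take $\Psi=\Phi$. For $\alpha>1$, write $\Phi$ in the form $r=r'+\partial_\theta A(\theta,r')$, $\theta'=\theta+r'+\partial_{r'}A(\theta,r')$ with $A(0,0)=0$. The function $A$ is periodic in $\theta$ by exactness. Gevrey bounds are preserved, with a smaller $L$, under composition and inversion~\cite{Ko79,LMS19}. So $\nabla A$ has Gevrey norm $\OO(\varepsilon)$. Multiply $A$ by a fixed Gevrey cut-off function equal to $1$ for $|r'|\leq6$, and extend the product periodically in $r'$. Its Fourier coefficients are $\OO(\varepsilon\exp(-c_1|k|^{1/\alpha}))$. For $|k|\leq Q$ we have $|k|s\leq c|k|^{1/\alpha}$, so the partial sum over $|k|\leq Q$ generates the required map $\Psi$.

\emph{Step 2: two types of points.} Put $\gamma=\varepsilon^{1/2-3\delta}$. Below, $k$ and $k'$ are nonzero integer vectors of norm at most $\varepsilon^{-\delta}$. Call $r$ \emph{non-resonant} if $\|k\cdot r\|_\Z>\gamma$ for all $k$. Call it \emph{doubly resonant} if $\|k\cdot r\|_\Z\leq2\gamma$ and $\|k'\cdot r\|_\Z\leq2\gamma$ for some linearly independent $k,k'$.

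Let $t_1$ be the first time with $|r(t_1)-r(0)|\geq2$; if there is none, the claim about the orbit is trivial. We show that $r(t_0)$ is of one of the two types for some $t_0\leq t_1$. Otherwise, for each $t\leq t_1$ there is $k_t$ with $\|k_t\cdot r(t)\|_\Z\leq\gamma$. Since $|r(t+1)-r(t)|\leq\varepsilon$ and no point is doubly resonant, all the $k_t$ are multiples of one primitive vector $k$. So $k\cdot r(t)$ stays within $\gamma$ of the fractions with denominators at most $\varepsilon^{-\delta}$. These are $\varepsilon^{2\delta}$-separated, and $\gamma=o(\varepsilon^{2\delta})$. Hence $k\cdot r(t)$ varies by at most $2\gamma$. Some coordinate $r_i$ varies by at least $2$, so $e_i$ is not parallel to $k$, and $\|r_i(t)\|_\Z\leq\varepsilon$ at some time. At that time $r(t)$ is doubly resonant, a contradiction.

Put $r^0=r(t_0)$. It suffices to show that $|r(t)-r^0|\leq1/2$ during the next $\exp(\varepsilon^{-a})$ steps.

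\emph{Step 3: a doubly resonant point.} After renumbering, $\Delta=k_1k_2'-k_2k_1'\neq0$. By Dirichlet's theorem, there is an integer $1\leq T_0\leq Q^{n-2}$ with $\|T_0r^0_i\|_\Z\leq1/Q$ for $3\leq i\leq n$. By Cramer's rule, $\Delta r_1^0$ and $\Delta r_2^0$ are integer combinations of $k\cdot r^0$ and $k'\cdot r^0$, with coefficients $\OO(\varepsilon^{-\delta})$, and of $r^0_3,\dots,r^0_n$, with coefficients $\OO(\varepsilon^{-2\delta})$. Put $T=|\Delta|T_0$. Since $Q^{n-2}\varepsilon^{1/2}=1/Q$, we obtain
\begin{gather*}
T\leq2\varepsilon^{-2\delta}Q^{n-2},\qquad\|Tr^0\|_\Z=\OO(\varepsilon^{-4\delta}/Q).
\end{gather*}
Let $r_\ast=\omega$ be the point of $T^{-1}\Z^n$ nearest to $r^0$, and let $\rho=\varepsilon^{-5\delta}/(TQ)\geq\gamma/2$. Then $|r^0-r_\ast|=o(\rho)$, $\varepsilon=o(\rho^2)$ and $1/\mu=c\,\varepsilon^{-a-\delta}$. Also $\rho\leq\mu s<s$. Lemma~\ref{Lem4} gives the required confinement.

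\emph{Step 4: a non-resonant point.} Put $\rho_1=\varepsilon^{1/2-\delta}$ and $r=r^0+\rho_1I$. We work on the domain $|\operatorname{Re}I|<1$, $|\im\theta|<s$, $|\im I|<s$. In this step, the estimates hold together with all derivatives in $(\theta,I)$. We have
\begin{gather}\label{nf}
\Psi=\exp(h)\circ(\id+v),\qquad h(I)=r^0\cdot I+\frac{\rho_1}2\,I\cdot I+\OO(\rho_1\varepsilon^{2\delta}),\qquad v=\OO(\rho_1\nu),
\end{gather}
with $\nu=\varepsilon^{2\delta}$. One averaging step replaces $\nu$ by $\nu^2$, as follows.

By \eqref{ham}, $v=J\nabla b+\OO(\rho_1^2\nu^2)$ with $b=\OO(\rho_1\nu)$. Let $\bar b(I)$ be the mean of $b$, and let $\tilde b$ be the sum of its harmonics with $0<|k|\leq\varepsilon^{-\delta}$. The rest of $b$ is smaller than any power of $\varepsilon$. For these $k$ we have $|k|\rho_1\leq\varepsilon^\delta\gamma$, and so $|e^{2\pi ik\cdot\nabla h}-1|\geq\gamma$. Each derivative in $I$ of the reciprocal of this divisor brings a bounded factor. Hence the equation $\chi\circ\exp(h)-\chi=\tilde b$ has a real solution $\chi=\OO(\nu)$, and
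\begin{align*}
\exp(-\chi)\circ\Psi\circ\exp(\chi)&=\exp(h)\circ\exp(-\chi-\tilde b)\circ(\id+v)\circ\exp(\chi)\\
&=\exp(h+\bar b)\circ\big(\id+\OO(\rho_1\nu^2)\big).
\end{align*}
Here we used that $\exp(-\chi-\tilde b)\circ\exp(\chi)=\id-J\nabla\tilde b+\OO(\rho_1\nu^2)$, and that conjugation by $\exp(\chi)$ changes $\id+v$ by $\OO(\rho_1\nu^2)$. All the maps are real and have derivatives close to the identity, so the domain shrinks only by a factor $1-o(1)$.

After a number of steps depending only on $n$ and $\delta$, we reach \eqref{nf} with $\nu\leq\varepsilon^{4n+3}$. Return to the scale $r=r^0+\rho_1I$, and let $\hat r$ be the new action of the orbit at time $t_0$. In the new variables the orbit is a $(\zeta/\varepsilon)$-orbit, and the frequency map $\Omega(r)=\nabla_Ih$ has derivative within $\OO(\varepsilon^{2\delta})$ of the identity.

By Dirichlet's theorem, there exist $T\leq\varepsilon^{-2n}$ and $\omega\in T^{-1}\Z^n$ with $|\Omega(\hat r)-\omega|\leq\varepsilon^2/T$. Put $\rho=\varepsilon/T$, and define $r_\ast$ by $\Omega(r_\ast)=\omega$. Then $|\hat r-r_\ast|=o(\rho)$ and $\nu=o(\rho^2)$. Since $s\geq c\,\varepsilon^{1/2}$, we also have $\rho=o(\rho_1s)$. So Lemma~\ref{Lem4} applies with the width $s/2$ and $\mu=\OO(\varepsilon^{1/2})$. As $a<a_\ast\leq1/2$, it again gives the required confinement.

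Finally, let $W\subset\mathcal K$ be a wandering Borel set. The sets $\Phi^t(W)$, $0\leq t\leq\exp(\varepsilon^{-a})$, are disjoint, have equal measures and lie in $\T^n\times[-4,4]^n$. This gives the bound for $\mathfrak m(\varepsilon)$.
\end{proof}

\section{Examples}

\subsection{Example 1}
Let $n=2$ and $\alpha=2$. The bounds \eqref{LMS} place the exponent between $1/8$ and $1/2$. By Theorem~\ref{Th5}, it equals $1/4$. The clock consists of the single angle $\theta_2$, which lingers near $1/2$ and makes one turn every $q=\exp(\OO(\varepsilon^{-1/4}))$ steps.

\subsection{Example 2}
Let $n=2$ and $\alpha=1$. Here \eqref{LMS} gives only the upper bound $\exp(-c\,\varepsilon^{-1/4})$, whereas $\mathfrak m(\varepsilon)=\exp(-\varepsilon^{-1/2+o(1)})$. On the wandering ball of Section~\ref{sec3} we have $r_1(t)=t/q^2+\OO(1/q)$ for all $t\geq0$. So the whole ball covers each unit of action in the time $\exp(\OO(\varepsilon^{-1/2}))$. By Theorem~\ref{Th4}, the exponent $1/2$ cannot be decreased even for a single orbit that drifts to infinity.

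\section{Conclusion}

The largest measure, capacity and inner radius of wandering domains near the integrable twist map are all governed by the exponent $1/(2(n-1)\alpha)$. This is also the exponent of the fastest long-distance drift of one orbit. The two agree because a locked motion can carry a ball whose radius is a fixed power of its speed: after rescaling, Theorem~\ref{Th2} applies with constants that depend only on the dimension.

Two questions remain open. We have not proved the upper bound at the endpoint, in the form $\exp(-c\,\varepsilon^{-a_\ast})$. Also, like the examples of~\cite{LMS19}, our construction concerns the map $\Phi_0$. It uses the periodicity of $\Phi_0$ in the actions, and other convex integrable maps would require a different reference motion.

\end{document}
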